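\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\uv}{\underline{v}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[The interior $C^2$ estimate for $\sigma_2$ type equations]
{The interior $C^2$ estimate for $\sigma_2$ type equations: a necessary and sufficient condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification: 35J60, 35J96, 35B45, 53C42}
\thanks{Keywords: interior $C^2$ estimate, $\sigma_2$ equation, Ma--Trudinger--Wang condition, scalar curvature equation}

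\begin{abstract}
We determine, in every dimension $n\ge2$, which equations $\sigma_2(g^{-1}(D^2u-A))=f$, with $g$, $A$, $f$ depending on $(x,u,Du)$, have an interior $C^2$ estimate. The estimate holds if and only if $A$ satisfies a traced form of the weak Ma--Trudinger--Wang condition and, when $n\ge3$, $g$ is conformal to the metric induced on the graph by a quadratic form on $\R^{n+1}$. In particular, it holds for the scalar curvature equation in every Riemannian or Lorentzian manifold. The proof uses a new auxiliary function, obtained from the solution by one step of a Hamilton--Jacobi flow.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{1.1}
\sigma_2(g^{-1}W)=f,\qquad W=D^2u-A,
\end{equation}
in dimension $n\ge2$. Here $\sigma_2(g^{-1}W)=\sum_{i<j}\lambda_i\lambda_j$, where the $\lambda_i$ are the eigenvalues of $W$ with respect to $g$. The positive definite matrix $g$, the symmetric matrix $A$ and the positive function $f$ are evaluated at $J_u(x)=(x,u(x),Du(x))$. A solution is \emph{admissible} if $\sum\lambda_i>0$, and the equation is then elliptic. We ask when $D^2u$ can be bounded at an interior point in terms of $C^1$ data alone.

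For $\det D^2u=f$ in the plane such a bound is the theorem of Heinz \cite{H59}. Chen, Han and Ou \cite{CHO} reproved it by the maximum principle, with a view to the equation $\sigma_2(D^2u)=f$ in higher dimensions. For $\sigma_k$ with $k\ge3$ it is false, by the examples of Pogorelov \cite{P78} and Urbas \cite{U90}. For $\sigma_2$ it was obtained by Warren--Yuan \cite{WY} and Qiu \cite{Q} when $n=3$, by Guan--Qiu \cite{GQ} under a lower bound for $\sigma_3$, and by Shankar--Yuan \cite{SY} when $n=4$. Recently Li--Wu \cite{LW} proved it in all dimensions, and Chen--Zhou--Zhu \cite{CZZ} treated H\"older continuous $f$. Qiu--Yan \cite{QY} then proved the interior curvature estimate for graphs of constant positive scalar curvature in $\R^{n+1}$; see also Fan--Shankar \cite{FS}.

In geometry and in optimal transport, however, the equation usually has the general form \eqref{1.1}, and then the estimate may fail. This is shown by the Heinz--Lewy example in the plane (see \cite{Sch}) and by its conformal version in \cite{STW}. Heinz's theory allows $A$ to depend on $Du$ only under special structure conditions \cite{Sch}. Interior estimates also hold under the strict condition of Ma--Trudinger--Wang \cite{MTW, JT}, but that condition excludes $A=0$. Under its weak form, for Monge--Amp\`ere type equations, one has the Pogorelov estimates of Liu--Trudinger \cite{LT} and, for planar optimal transport, the $C^1$ regularity theorem of Figalli--Loeper \cite{FL}. Loeper \cite{Lo} showed that the weak form is necessary for the regularity of optimal maps.

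We give a complete answer for \eqref{1.1}. Let $g,A,f$ be smooth on an open set $\mathcal U$ of points $J=(x,z,p)\in\R^n\times\R\times\R^n$, and assume that the fibres $\{p:(x,z,p)\in\mathcal U\}$ are convex. We say that \eqref{1.1} \emph{has the interior $C^2$ estimate} if for every compact $\mathcal K\subset\mathcal U$ and every $R>0$ there is a constant $C$ such that
\begin{equation}\label{1.2}
|D^2u(x_0)|\le C
\end{equation}
for all $x_0$ and all admissible solutions $u\in C^4(B_R(x_0))$ with $J_u(B_R(x_0))\subset\mathcal K$.

For a covector $\xi\neq0$ put $\partial_\xi=\xi_k\,\partial/\partial p_k$ and $\xi^\perp=\{\zeta\in\R^n:\xi\cdot\zeta=0\}$. For a subspace $V$ and a bilinear form $M$, let $\tr^J_VM$ be the trace of $M|_V$ with respect to $g(J)$.

\begin{theorem}\label{th1.1}
Let $n\ge2$. Equation \eqref{1.1} has the interior $C^2$ estimate if and only if the following two conditions hold for all $J\in\mathcal U$ and all $\xi\ne0$:
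\begin{itemize}
\item[(H1)] on $\xi^\perp$, the form $\partial_\xi g(J)$ is a multiple of $g(J)$;
\item[(H2)] $\tr^J_{\xi^\perp}\partial_\xi^2A(J)\ge0$.
\end{itemize}
\end{theorem}

Neither condition involves $f$. For $n=2$, (H1) is vacuous and (H2) is the weak Ma--Trudinger--Wang condition. So this condition exactly delimits Heinz's theorem, whether or not $A$ comes from a cost function. For $n\ge3$, (H2) asks only for a trace of the Ma--Trudinger--Wang tensor to be nonnegative. Condition (H1) then says that, up to a positive factor,
\begin{equation}\label{1.3}
g_{ij}=\bar g_{ij}+\bar g_{i,n+1}\,p_j+\bar g_{j,n+1}\,p_i+\bar g_{n+1,n+1}\,p_ip_j
\end{equation}
for a symmetric form $\bar g(x,z)$ on $\R^{n+1}$, which may be degenerate or indefinite (Proposition \ref{prop2.2}).

The estimate of Li--Wu is the case $g=I$, $A=0$. Taking $g=g(x)$ and $A$ affine in $p$ gives the estimate for $\sigma_2(\nabla^2u+\chi(x))=f$ on any Riemannian manifold. The next consequence contains the estimate of Qiu--Yan.

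\begin{corollary}\label{cor1.2}
Let $\bar g$ be a Riemannian or Lorentzian metric on an open subset of $\R^{n+1}$, and let $\psi(X,\mathbf n)$ be a smooth positive function of a point and a unit vector. Let $\Sigma$ be the graph of $u\in C^4(B_R(x_0))$, spacelike in the Lorentzian case, whose principal curvatures satisfy $\sigma_2(\kappa)=\psi(X,\mathbf n)$. Then $|\kappa(x_0)|\le C$, where $C$ depends only on $\bar g$, $\psi$, $R$ and a compact set of non-vertical (spacelike) hyperplanes containing the tangent planes of $\Sigma$.
\end{corollary}

\begin{remark}
When $g$ has the form \eqref{1.3}, the constant in \eqref{1.2} depends on the coefficients only through the $C^2$ norms of $\bar g,A,f$ and lower bounds for $g,f$ on a suitable compact subset of $\mathcal U$. It is not explicit, since Lemma \ref{lem3.3} is proved by compactness. Higher interior estimates follow from the Evans--Krylov theorem.
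\end{remark}

\begin{remark}
As in Mooney \cite{M21} and in \cite{LW, QY}, our plan is to find a comparison function and then prove a Pogorelov estimate in the manner of Chou--Wang \cite{CW} and \cite{LT}. In \cite{LW, QY} the comparison function solves a Dirichlet problem, which is not known to be solvable for general $g$ and $A$. We build it from $u$ itself by a Lax--Oleinik formula. The Hamiltonian is modelled on the test functions of \cite{GQ, Q} and the barrier of \cite{LW}. The use of a point of twice differentiability comes from \cite{SY}. Lemma \ref{lem3.2} uses the method of Ishii--Lions \cite{IL}, and the change of coordinates in Section 4 adapts the rotation in \cite{CNS}.
\end{remark}

Section 2 contains the algebra of the operator, the meaning of (H1), and examples. The auxiliary function is constructed in Section 3. We prove the sufficiency of (H1) and (H2) in Section 4, and their necessity in Section 5.

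\section{The operator and the structure conditions}

The following elementary facts are well known.

\begin{proposition}\label{prop2.1}
Let $W$ be symmetric with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, and suppose that $\sigma_1(W)>0$ and $C_0^{-1}\le\sigma_2(W)\le C_0$. Put
\[
F^{ii}=\sigma_1(W)-\lambda_i,\qquad \tau=\Big(1+\sum_{i\ge2}\lambda_i^2\Big)^{1/2}.
\]
Then, with positive constants depending only on $n$ and $C_0$,
\begin{align}
\label{2.1}&|W|+\tau\le C\lambda_1,\qquad c\,\tau^2/\lambda_1\le F^{11}\le C\tau^2/\lambda_1\le C\tau,\\
\label{2.2}&|F^{ii}-\lambda_1|\le C\tau\quad(i\ge2),\qquad \tr_VW\ge F^{11}\quad\text{for every hyperplane }V,\\
\label{2.3}&\sum F^{ii}\le C\lambda_1,\qquad\sum F^{ii}|\lambda_i|\le C\lambda_1\tau,\qquad \sum F^{ii}\lambda_i^2\le C\lambda_1\tau^2 .
\end{align}
Moreover, for every symmetric $M$ and every covector $\theta\ne0$,
\begin{equation}\label{2.4}
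\sigma_2(M+\theta\otimes\theta)=\sigma_2(M)+|\theta|^2\tr_{\theta^\perp}M .
\end{equation}
\end{proposition}

\begin{proof}
Since $\sigma_1^2=|W|^2+2\sigma_2$, we have $|W|<\sigma_1\le n\lambda_1$ and $\lambda_1\ge c$. Also $F^{11}(\sigma_1+\lambda_1)=2\sigma_2+\sum_{i\ge2}\lambda_i^2$. This gives \eqref{2.1}. If $\nu$ is a unit normal of $V$, then $\tr_VW=\sigma_1-W(\nu,\nu)\ge F^{11}$. The remaining inequalities follow at once. Finally, \eqref{2.4} follows from $2\sigma_2(M)=(\tr M)^2-|M|^2$.
\end{proof}

Two consequences will be used often. For an admissible solution, an upper bound for $D^2u$ is a bound for $|D^2u|$. And by \eqref{2.4}, if $\sigma_1(M),\sigma_2(M)>0$ and $M'\ge M$, then $\sigma_2(M')\ge\sigma_2(M)$.

Let $\nu_p=(-p,1)$ and $T_p=\ker\nu_p\subset\R^{n+1}$. We identify $\R^n$ with $T_p$ by the lift $\zeta\mapsto(\zeta,p\cdot\zeta)$. Then \eqref{1.3} reads $g=\bar g|_{T_p}$. Observe that
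\begin{equation}\label{2.5}
\text{the lift of $\zeta\in\xi^\perp$ to $T_{p+s\xi}$ does not depend on $s$.}
\end{equation}
Hence every positive multiple of \eqref{1.3} satisfies (H1). The converse also holds.

\begin{proposition}\label{prop2.2}
Let $n\ge3$ and assume {\rm(H1)}. Then, locally in $(x,z)$, there is a smooth symmetric form $\bar g(x,z)$ on $\R^{n+1}$ such that $g$ is a positive multiple of $\bar g|_{T_p}$.
\end{proposition}

\begin{proof}
Fix $(x,z)$ and regard $g(x,z,p)$ as a quadratic form $g_p$ on $T_p$. Integrating (H1) along the segment from $p$ to $q$, we see that $g_p$ and $g_q$ are proportional on $T_p\cap T_q$.

Take affinely independent points $p^1,p^2,p^3$ of the fibre, and write $T_i=T_{p^i}$. Since $n\ge3$, any three hyperplanes of $\R^{n+1}$ have a common nonzero vector. Rescale the three forms $g_{p^i}$ so that they agree on such a vector. They then agree on the intersections $T_i\cap T_j$. Use the $\nu_{p^i}$ as the first three coordinates on $\R^{n+1}$. Every quadratic monomial omits at least one of these coordinates, so there is a unique quadratic form $\bar g$ extending the three rescaled forms. It depends smoothly on $(x,z)$.

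Now let $p$ lie off the three lines through pairs of the $p^i$. Then $g_p=c_i\bar g$ on $T_p\cap T_i$, and the $c_i$ coincide because $T_p\cap T_i\cap T_j\ne\{0\}$. Thus the quadratic form $g_p-c_1\bar g$ vanishes on three distinct hyperplanes of $T_p$, and so it is zero. By continuity, $\bar g|_{T_p}$ is a multiple of $g_p$ for every $p$. The factor is positive, since $\bar g>0$ on $T_1$.
\end{proof}

\begin{example}[Hypersurfaces]\label{ex2.3}
In the setting of Corollary \ref{cor1.2}, let $\bar\Gamma$ be the Christoffel symbols of $\bar g$, and put $|\nu_p|=|\bar g^{-1}(\nu_p,\nu_p)|^{1/2}$. Up to sign, the second fundamental form of the graph is $|\nu_p|^{-1}(D^2u-A)$, where
\[
A(\zeta,\zeta)=-\nu_p\big(\bar\Gamma(\hat\zeta,\hat\zeta)\big),\qquad\hat\zeta=(\zeta,p\cdot\zeta).
\]
So the curvature equation is \eqref{1.1} with $g=\bar g|_{T_p}$ and $f=|\nu_p|^2\psi$. Replacing $z$ by $-z$ if necessary, $u$ is admissible. By \eqref{2.5}, $A(p+s\xi)|_{\xi^\perp}$ is affine in $s$, so (H2) holds with equality. In the Lorentzian case, the set of $p$ for which $\nu_p$ is timelike with a given local time orientation is convex. Hence Corollary \ref{cor1.2} follows from Theorem \ref{th1.1}.

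The Weingarten equation $\sigma_2(\kappa_1-a,\dots,\kappa_n-a)=\psi$, with $a$ constant, adds the term $a|\nu_p|g$ to $A$. The function $p\mapsto|\nu_p|$ has positive definite Hessian in the Riemannian case and negative definite Hessian in the Lorentzian case. So the estimate holds exactly when $a\ge0$ in the first case, and exactly when $a\le0$ in the second.
\end{example}

\begin{example}
Let $g=I$. For $A=a|p|^2I+b\,p\otimes p$, the estimate holds if and only if $a\ge0$. For $n\ge3$ and $A=|p|^2\operatorname{diag}(1,\dots,1,-1)$ it holds, although the weak Ma--Trudinger--Wang condition fails.
\end{example}

\begin{example}[Anisotropic scalar curvature]
Let $n\ge3$, $A=0$ and $g^{-1}=D^2\Phi(p)>0$. Condition (H1) implies that the cubic form $D^3\Phi$ vanishes on all $D^2\Phi$-orthonormal triples. Since the harmonic cubics form an irreducible $O(n)$-module, the trace-free part of $D^3\Phi$ is then zero. By the Maschke--Pick--Berwald theorem \cite{NS}, the graph of $\Phi$ lies on a quadric. For every other $\Phi$, and every $f$, the equation $\sigma_2(D^2\Phi(Du)D^2u)=f$ has no interior $C^2$ estimate.
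\end{example}

\section{The auxiliary function}

Assume (H1). Multiplying $g$ by a positive function changes only $f$, and does not affect (H2). So for $n\ge3$ we may assume \eqref{1.3}, locally in $(x,z)$. For $n=2$ we may take $g=I$, because $\sigma_2(g^{-1}W)=\det W/\det g$.

Each fibre of $\mathcal K$ is a compact subset of a convex fibre of $\mathcal U$, and $|Du|$ is bounded. After a finite covering and a translation, it is therefore enough to bound $|D^2u(0)|$ in the following situation.

\smallskip
\emph{The sets $P\subset P'\subset P''\subset\{|p|\le K\}$ are compact and convex, each of the first two lying in the interior of the next. The coefficients are defined on $\Omega\times P''$, where $\Omega=\overline B_{3r}\times[-3Kr,3Kr]$ and $r\le1\le K$, and $g$ is given by \eqref{1.3}. The function $u\in C^4(\overline B_{3r})$ is an admissible solution with $u(0)=0$ and $Du\in P$.}
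\smallskip

In Sections 3 and 4, constants depend only on $n,r,K,P,P',P''$, the $C^2$ norms of $\bar g,A,f$, and lower bounds for $g$ and $f$, unless we say otherwise. We call a $C^2$ function $\uv$ \emph{$\delta$-good at $x$} if $D\uv(x)\in P'$, $|D^2\uv(x)|\le1/\delta$, and
\begin{equation}\label{3.1}
\tr_V^J\big(D^2\uv(x)-A(J)\big)\ge\delta,\qquad J=(x,u(x),D\uv(x)),
\end{equation}
for every hyperplane $V\subset\R^n$. The aim of this section is the following statement, which does not use (H2).

\begin{proposition}\label{prop3.1}
There is a constant $\delta_0>0$ with the following property. For each solution $u$ there are a ball $B\subset B_{2r}$ containing $0$ and a continuous function $\eta:\overline B\to[0,1/\delta_0]$ such that:
\begin{itemize}
\item[(i)] $\eta(0)\ge\delta_0$, and $\eta=0$ on $\partial B$;
\item[(ii)] if $\eta(x)>0$, there is a function $\uv$, $\delta_0$-good at $x$, such that $\uv-u\le\eta$ near $x$, with equality at $x$.
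\end{itemize}
\end{proposition}

We first construct such a function on one small ball, whose position we cannot choose. This needs a H\"older estimate that is valid at the quadratic scale.

\begin{lemma}\label{lem3.2}
There are constants $\ve_1,\Lambda>0$ with the following property. Let $B_{2\rho}$ be a ball in $B_{3r}$, with any centre, and let $\ell$ be affine. If $|u-\ell|\le m$ in $B_{2\rho}$ and $\rho^2\le m\le\ve_1\rho$, then
\[
|(u-\ell)(x)-(u-\ell)(y)|\le\Lambda m\,(|x-y|/\rho)^{1/2}\qquad\text{for }x,y\in B_\rho .
\]
\end{lemma}

\begin{proof}
Fix $x_1\in B_\rho$ and $\Lambda\ge4$. It suffices to show that
\[
(u-\ell)(x)-(u-\ell)(y)-\Lambda m\,(|x-y|/\rho)^{1/2}-8m|x-x_1|^2/\rho^2\le0
\]
on $\overline B_{2\rho}\times\overline B_{2\rho}$. Suppose that the left side has a positive maximum at $(x,y)$. Then $|x-x_1|<\rho/2$ and $0<|x-y|<\rho/4$, so the maximum is interior. The first order conditions give $|Du(x)-Du(y)|\le8m/\rho$, whence $|J_u(x)-J_u(y)|\le C\ve_1$. Put
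\[
a=\frac{\Lambda m}{\rho^{1/2}|x-y|^{3/2}}\ge\frac{\Lambda m}{\rho^2}\ge\Lambda,\qquad e=\frac{x-y}{|x-y|},\qquad M=D^2u(x)-\frac{16m}{\rho^2}I .
\]
The second order conditions say that, for all $\zeta$ and $\zeta'$,
\[
M(\zeta,\zeta)-D^2u(y)(\zeta',\zeta')\le\tfrac a2|\zeta-\zeta'|^2-\tfrac{3a}4\big(e\cdot(\zeta-\zeta')\big)^2 .
\]
Taking $\zeta'=0$ gives $M\le\frac a2I$ and $M(e,e)\le-\frac a4$. Taking $\zeta'=\zeta$, and then $\zeta=-\zeta'=e$, gives $D^2u(y)\ge M+a\,\theta\otimes\theta$ for some unit covector $\theta$.

We have $W(x)=M+O(a/\Lambda)$. So for large $\Lambda$ the eigenvalues at $x$ satisfy $\lambda_1\le Ca$ and $\lambda_n\le-ca$, and then $F^{11}\ge ca$ by \eqref{2.1}. By \eqref{2.2} and \eqref{2.4}, the matrix $W(x)+a\,\theta\otimes\theta$ has $\sigma_1\ge ca$ and $\sigma_2\ge ca^2$ with respect to $g(J_u(x))$. Its norm is at most $Ca$. If $\ve_1$ and $1/\Lambda$ are small, the same bounds hold, with a smaller $c$, for
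\[
M+a\,\theta\otimes\theta-A(J_u(y))\le W(y)
\]
with respect to $g(J_u(y))$. Hence $f(J_u(y))\ge ca^2\ge c\Lambda^2$, which is false for large $\Lambda$.
\end{proof}

\begin{lemma}\label{lem3.3}
There is a constant $\delta>0$ with the following property. For each solution $u$ there are $\bar x\in B_{r/2}$, $\sigma\in(\delta,r/2]$ and a quadratic polynomial $v_0$ such that $v_0-u\ge\delta$ on $\overline B_\delta(\bar x)$, $v_0<u$ on $\partial B_\sigma(\bar x)$, and $v_0$ is $\delta$-good at every point of $\overline B_\sigma(\bar x)$.
\end{lemma}

\begin{proof}
Suppose that the statement with $\delta=1/j$ fails for a solution $u_j$. The coefficients may depend on $j$, subject to the same bounds. Passing to a subsequence, the coefficients converge uniformly and $u_j\to u$ uniformly. We show that the $K$-Lipschitz function $u$ has a second order Taylor polynomial at some point.

Put $k=16K/r$. Let $E_j$ be the set of maximum points over $\overline B_r$ of the functions $u_j-\frac k2|\cdot-y|^2$, where $|y|\le r/4$. Then $E_j\subset\overline B_{3r/8}$. On $E_j$ we have $D^2u_j\le kI$, hence $|D^2u_j|\le C$. The map $x\mapsto x-Du_j(x)/k$ sends $E_j$ onto $\overline B_{r/4}$, so $|E_j|\ge c$ by the area formula. Thus $E=\limsup E_j$ has positive measure. The semiconcave function
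\[
\bar u(x)=\min_{|y|\le r/4}\Big\{\tfrac k2|x-y|^2+\max_{\overline B_r}\big(u-\tfrac k2|\cdot-y|^2\big)\Big\}
\]
agrees with $u$ on $E$. By Alexandrov's theorem, $E$ contains a density point $\bar x$ at which $\bar u$ has a second order Taylor polynomial $Q$.

Let $m(\rho)=\sup_{B_\rho(\bar x)}|u-Q|$. Every point of $B_\rho(\bar x)$ lies within $o(\rho)$ of $E\cap B_\rho(\bar x)$, and $|u-Q|=o(\rho^2)$ on the latter set. Since $u$ is Lipschitz, $m(\rho)=o(\rho)$. For small $\rho$ we may therefore apply Lemma \ref{lem3.2} to $u_j$, with $\ell$ the affine part of $Q$ at $\bar x$ and $m=m(2\rho)+(1+2|D^2Q|)\rho^2$. Letting $j\to\infty$ and using the density once more, we get
\[
m(\rho)\le o(\rho^2)+o(1)\big(m(2\rho)+\rho^2\big).
\]
So $\mu(\rho)=m(\rho)/\rho^2$ satisfies $\mu(\rho)\le\frac12\mu(2\rho)+o(1)$. Iterating, we find that $\mu$ is bounded, and then that $\mu(\rho)\to0$ as $\rho\to0$.

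For $0<\ve\le1$, the function $u_j-Q-\ve|\cdot-\bar x|^2$ now has local maxima at points $x_j\to\bar x$. There $Du_j(x_j)\to DQ(\bar x)$ and $D^2u_j(x_j)\le D^2Q+2\ve I$. By \eqref{2.1} and \eqref{2.2}, letting $j\to\infty$ and then $\ve\to0$, we obtain $DQ(\bar x)\in P$ and
\[
\tr_V^J\big(D^2Q-A(J)\big)\ge c>0,\qquad J=(\bar x,u(\bar x),DQ(\bar x)),
\]
for all hyperplanes $V$. Put $v_0=Q+\ve(\frac12\sigma^2-|x-\bar x|^2)$, choosing first $\ve$ and then $\sigma$ small. Then $v_0>u$ at $\bar x$ and $v_0<u$ on $\partial B_\sigma(\bar x)$. All the required properties hold for $u$ with strict inequalities, for some $\delta>0$. They therefore hold for $u_j$ when $j$ is large, a contradiction.
\end{proof}

The next lemma is the main step. It reaches from an arbitrarily small ball to one of fixed size.

\begin{lemma}\label{lem3.4}
For every $\delta\in(0,r/2]$ there is a constant $\delta_1>0$ with the following property. For each solution $u$ and each $\bar x\in B_{r/2}$ there is a continuous function $\eta_1<\delta$ on $\overline B_r(\bar x)$ such that:
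\begin{itemize}
\item[(i)] $\eta_1\ge\delta_1$ on $\overline B_{r/2}(\bar x)$, and $\eta_1<0$ on $\partial B_r(\bar x)$;
\item[(ii)] if $\delta\le|x-\bar x|<r$, there is a function $\uv$, $\delta_1$-good at $x$, such that $\uv-u\le\eta_1$ near $x$, with equality at $x$.
\end{itemize}
\end{lemma}

\begin{proof}
Translate $\bar x$ to the origin, and extend $u|_{\overline B_{2r}}$ to a $K$-Lipschitz function on $\R^n$. With $\beta=\delta/(4K)$, define
\begin{gather*}
\chi=x\cdot p+\frac\beta2|p|^2,\qquad \mu=e^{\Lambda\chi},\qquad
\phi=\frac\mu\Lambda+\frac\alpha2\Big(\frac{r^2}2-|x|^2\Big),\\
H(x,p)=\frac{e^{N\phi}-1}{N}.
\end{gather*}
The large constants $\Lambda,\alpha,N$ and a small constant $t>0$ will be chosen in this order. We require from the start that
\begin{equation}\label{3.2}
\alpha\ge\max(1,\mu),\qquad \frac{\alpha r^2}4>\frac\mu\Lambda,\qquad N\ge\frac\Lambda\mu\qquad\text{for }|x|\le r,\ |p|\le K .
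\end{equation}
In this proof, $c$ and $C$ may depend on $\delta$ but not on $\Lambda,\alpha,N,t$. The constant $C'$ may depend on everything except $t$.

The function $H$ is superlinear in $p$, and $H_{pp}>0$. Let $H^*(x,h)$ be its Legendre transform in $p$, and define
\begin{equation}\label{3.3}
\eta_1(x)=\max_{h\in\R^n}\big\{u(x+th)-tH^*(x,h)\big\}-u(x).
\end{equation}
Taking $h=0$ gives $\eta_1\ge t\inf_pH(x,p)$, which is at least $t\alpha r^2/8$ when $|x|\le r/2$. The Lipschitz bound gives $\eta_1\le t\max_{|p|\le K}H(x,p)$. This is negative when $|x|=r$, by \eqref{3.2}, and it is less than $\delta$ when $t$ is small. It remains to prove (ii).

\emph{Step 1. Support functions.} Fix $x$ with $\delta\le|x|<r$. Let $h$ be a maximizer in \eqref{3.3}, and put $y=x+th$ and $q=H^*_h(x,h)$. The Lipschitz bound gives $|q|\le K$, and $h=H_p(x,q)$. Hence $y\in B_{2r}$ for small $t$, and $q=Du(y)\in P$. From now on $\chi,\mu,\phi,H$ and their derivatives are evaluated at $(x,q)$. Put $M=D^2u(y)$ and $s=te^{N\phi}$, so that $t/C'\le s\le C't$. The second order condition gives
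\begin{equation}\label{3.4}
M\le(tH_{pp})^{-1},\qquad\text{hence}\qquad|M|\le C'/t .
\end{equation}
For any matrix $\mathcal T$, put $h(x')=h+\mathcal T(x'-x)$ and
\[
\uv(x')=u\big(x'+th(x')\big)-tH^*\big(x',h(x')\big).
\]
Then $\uv-u\le\eta_1$ near $x$, with equality at $x$. Also $D\uv(x)=q+tH_x$, which lies in $P'$ for small $t$. Since $\phi_p=\mu\chi_p$ and $\phi_x=\mu q-\alpha x$, the point $J=(x,u(x),D\uv(x))$ satisfies
\[
|J-J_u(y)|\le Ct(|H_p|+|H_x|)\le C\alpha s .
\]
Given a hyperplane $V$, let $\{\zeta_i\}$ be a $g(J)$-orthonormal basis of $V$, and put
\[
m^2=\sum_i|M\zeta_i|^2,\qquad T=\tr_V^J\big(D^2\uv(x)-A(J)\big),\qquad T_0=\tr_V^{J_u(y)}W(y)>0 .
\]
Then
\begin{equation}\label{3.5}
\sum_i\big(M-A(J)\big)(\zeta_i,\zeta_i)\ge T_0-C\alpha s(1+m).
\end{equation}
We shall choose $\mathcal T$, independently of $V$, so that $|D^2\uv(x)|\le C'/t$ and $T\ge s$. This will prove (ii).

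Suppose first that $M$ has an eigenvalue below $-t^{-3/4}$. Take $\mathcal T=0$, so that $|D^2\uv(x)-M|\le C't$. At $y$ we have $\tau\ge ct^{-3/4}$ and $\lambda_1\le C'/t$. So $T_0\ge t^{-1/2}/C'$ by \eqref{2.1} and \eqref{2.2}. Now \eqref{3.4} and \eqref{3.5} give $T\ge t^{-1/2}/C'-C'\ge s$ for small $t$.

\emph{Step 2. The main inequality.} Suppose now that $M\ge-t^{-3/4}I$, and take $\mathcal T=H_{px}+H_{pp}M$. Differentiating the identity $DH^*(x,H_p(x,p))=(-H_x,p)$ shows that the quadratic form $D^2H^*$ has the value $H_{pp}(\pi,\pi)-H_{xx}(\zeta,\zeta)$ on the vector $(\zeta,H_{px}\zeta+H_{pp}\pi)$. With $\pi=M\zeta$ this yields
\begin{equation}\label{3.6}
D^2\uv(\zeta,\zeta)=M(\zeta,\zeta)+t\,D^2H\big((\zeta,M\zeta),(\zeta,M\zeta)\big)+t^2M(\mathcal T\zeta,\mathcal T\zeta).
\end{equation}
In particular $|D^2\uv(x)|\le C'/t$. Put $a_i=q\cdot\zeta_i+\chi_p\cdot M\zeta_i$. For $\zeta=\zeta_i$, the middle term of \eqref{3.6} equals
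\[
s\Big\{N(\mu a_i-\alpha\,x\cdot\zeta_i)^2+\mu\Lambda a_i^2+\mu\beta|M\zeta_i|^2+2\mu\,\zeta_i\cdot M\zeta_i-\alpha|\zeta_i|^2\Big\}.
\]
By \eqref{3.2}, the first two terms in the braces add up to at least $\frac{\Lambda\alpha^2}{2\mu}(x\cdot\zeta_i)^2$. The last term of \eqref{3.6} is at least $-C't^{5/4}(1+m^2)$. Let $x^V$ be the Euclidean projection of $x$ on $V$. Summing over $i$ and using \eqref{3.5}, we get
\[
T\ge T_0+s\Big\{\frac{c\Lambda\alpha^2}{\mu}|x^V|^2+\mu\beta m^2-C\alpha(1+m)\Big\}-C't^{5/4}(1+m^2).
\]
Since $1\le\alpha\le\alpha^2/\mu$, we have $C\alpha(1+m)\le\frac12\mu\beta m^2+C\alpha^2/\mu$. So for small $t$,
\begin{equation}\label{3.7}
T\ge T_0+s\Big\{\frac{\alpha^2}\mu\big(c\Lambda|x^V|^2-C_1\big)+\frac{\mu\beta}4m^2\Big\},
\end{equation}
where $C_1$ is independent of $\Lambda,\alpha,N,t$.

\emph{Step 3. Choice of the constants.} Fix $\Lambda$ with $c\Lambda\delta^2/4\ge C_1+1$. Then \eqref{3.7} gives $T\ge s$ whenever $|x^V|\ge\delta/2$.

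Now fix $\alpha$ as in \eqref{3.2}. The constants $C_2,\dots,C_5$ below are independent of $N$ and $t$. Suppose that $|x^V|<\delta/2$. By \eqref{3.7},
\[
T\ge T_0+s(m^2/C_2-C_3),
\]
so we may assume that $m^2\le C_2(C_3+1)$. Since $|x|\ge\delta$ and $|\beta q|\le\delta/4$, the vector $\chi_p=x+\beta q$ has distance at least $\delta/2$ from $V$. Moreover $tH_{pp}\ge sN\mu^2\chi_p\otimes\chi_p$, so \eqref{3.4} gives
\[
M(\chi_p,\chi_p)\le\frac1{sN\mu^2}.
\]
Every unit vector is a combination of $\chi_p$ and the $\zeta_i$ with bounded coefficients, and the vectors $M\zeta_i$ are bounded. Therefore $\lambda_1(y)\le C_4(1+1/(Ns))$. By \eqref{2.1} and \eqref{2.2},
\[
T_0\ge c/\lambda_1(y)\ge\min(1,Ns)/C_5 .
\]
Choose $N\ge C_5(C_3+1)$ satisfying \eqref{3.2}. Finally choose $t$ so small that $Ns\le1$ and the earlier smallness conditions hold. Then $T\ge s$ in all cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
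Take $\delta,\bar x,\sigma,v_0$ from Lemma \ref{lem3.3}, and then $\eta_1$ from Lemma \ref{lem3.4}. Let $\eta_0=\max(v_0-u,0)$ in $B_\sigma(\bar x)$, and $\eta_0=0$ elsewhere. Put $B=B_r(\bar x)$ and $\eta=\max(\eta_0,\eta_1)$. This function is continuous, it is bounded by a constant, and it satisfies (i). Where $\eta=\eta_0>0$, take $\uv=v_0$. Where $\eta=\eta_1>\eta_0$, we have $|x-\bar x|>\delta$, because $\eta_1<\delta\le\eta_0$ on $\overline B_\delta(\bar x)$. There we take $\uv$ from Lemma \ref{lem3.4}.
\end{proof}

\section{Proof of Theorem \ref{th1.1}: sufficiency}

We keep the setting of Section 3 and assume (H2). Let $\omega(p)=2K^2-|p|^2$, and consider on $\overline B$ the function
\begin{equation}\label{4.1}
\eta^\gamma\,\frac{\lambda_1}{\omega(Du)} ,
\end{equation}
where $\gamma\ge1$ is a large constant. It attains its maximum at a point $x_1\in B$ with $\eta(x_1)>0$. We shall prove that $\eta\lambda_1\le C$ at $x_1$. Since $\delta_0\le\eta(0)$ and $\eta\le1/\delta_0$, this bounds $\lambda_1(0)$, and hence $|D^2u(0)|$.

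Let $\uv$ be given by Proposition \ref{prop3.1} at $x_1$. If we replace $\eta$ by $\uv-u$, then \eqref{4.1} still has a local maximum at $x_1$. From now on $\eta$ denotes the $C^2$ function $\uv-u$. We may assume that $\lambda_1(x_1)$ is large.

\subsection*{Adapted coordinates}
We first write the equation in a form that does not depend on affine coordinates in $\R^{n+1}$. For a covector $\nu=k\nu_p$ with $k>0$ and a point $X=(x,z)$, put
\[
A(X,\nu)=kA(X,p),\qquad f(X,\nu)=k^2f(X,p),\qquad\omega(\nu)=k\,\omega(p),
\]
where $A$ is regarded as a form on $T_p$. If $\nu$ is such a conormal of the graph $\Sigma$, let
\[
W_\nu(Y,Z)=\nu(D_YZ)-A(X,\nu)(Y,Z)
\]
for tangent fields $Y,Z$. Then $W_\nu=kW$. Thus \eqref{1.1} says that $\sigma_2$ of $W_\nu$ with respect to $\bar g|_{T\Sigma}$ equals $f(X,\nu)$. This statement and the quotient $\lambda_1(W_\nu)/\omega(\nu)$ do not depend on $k$.

Let $X_1=(x_1,u(x_1))$ and $\bar p=Du(x_1)$. Let $\zeta_1,\dots,\zeta_n$ be $g$-orthonormal eigenvectors of $W(x_1)$ for $\lambda_1\ge\dots\ge\lambda_n$, with dual basis $\xi^1,\dots,\xi^n$. Put
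\[
E_k=(\zeta_k,\bar p\cdot\zeta_k),\qquad\theta^k=\bar g(X_1)(e_{n+1},E_k),\qquad E_{n+1}=e_{n+1}-\theta^kE_k .
\]
Use affine coordinates $(y,\tilde z)$ with origin $X_1$ and basis $E_1,\dots,E_{n+1}$. This change of coordinates and its inverse are bounded. Near the origin, $\Sigma$ is the graph of a function $\tilde u(y)$. The conormal $(-\tilde p,1)$ in the new coordinates equals $k\nu_p$, where
\begin{equation}\label{4.2}
k=1-\theta\cdot\tilde p,\qquad p=\bar p+\tilde p_j\xi^j/k .
\end{equation}
So $\tilde u$ solves an equation of the form \eqref{1.1}, \eqref{1.3}, whose coefficients $\tilde g,\tilde A,\tilde f$ have bounded derivatives up to order two at the origin. The function \eqref{4.1} equals $\eta^\gamma\tilde\lambda_1/\tilde\omega(D\tilde u)$, where $\tilde\omega(\tilde p)=k\,\omega(p)$. By \eqref{4.2},
\begin{equation}\label{4.3}
\tilde\omega_{\tilde p_j\tilde p_l}(0)=-2\,\xi^j\cdot\xi^l,\qquad\text{so}\qquad D^2\tilde\omega(0)\le-cI .
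\end{equation}

By \eqref{2.5}, the vectors $\zeta_2,\dots,\zeta_n$ are orthonormal for $g(X_1,\bar p+s\xi^1)$ for every $s$. So (H2) says that the function
\[
a(s)=\sum_{i\ge2}A(X_1,\bar p+s\xi^1)(\zeta_i,\zeta_i)
\]
is convex. By \eqref{4.2}, $\sum_{i\ge2}\tilde A_{ii}(0,0,se_1)=(1-\theta^1s)\,a\big(s/(1-\theta^1s)\big)$. Hence at the origin
\begin{equation}\label{4.4}
\sum_{i\ge2}\tilde A_{ii}=a(0),\quad\sum_{i\ge2}\tilde A_{ii,\tilde p_1}=a'(0)-\theta^1a(0),\quad\sum_{i\ge2}\tilde A_{ii,\tilde p_1\tilde p_1}=a''(0)\ge0 .
\end{equation}
On $\Sigma$ we have $x=x_1+(y_k-\theta^k\tilde u)\zeta_k$. So the derivatives of $\eta$ with respect to $y$ at the origin are
\begin{equation}\label{4.5}
\eta_k=(D\uv-\bar p)\cdot\zeta_k,\qquad\eta_{ii}=D^2\uv(\zeta_i,\zeta_i)-(1+\theta^k\eta_k)\,\tilde u_{ii},
\end{equation}
where $D\uv$ and $D^2\uv$ are taken in the old coordinates at $x_1$.

We now drop the tildes and compute at $y=0$. Subscripts denote derivatives in $y$, and $\varphi'=(\varphi_2,\dots,\varphi_n)$ for a function $\varphi(y)$. At this point
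\[
u=0,\quad Du=0,\quad g=I,\quad g_p=0,\quad W=\operatorname{diag}(\lambda_i),\quad u_{ij}=\lambda_i\delta_{ij}+O(1).
\]
Here $g_p=0$ because $E_{n+1}$ is $\bar g$-orthogonal to $E_1,\dots,E_n$. For a coefficient $h(y,z,p)$, write $\hat h=h\circ J_u$. Then, with no sum over $k$,
\begin{equation}\label{4.6}
\partial_k\hat h=O(1+|\lambda_k|),\qquad\partial_{kk}\hat h=h_{p_l}u_{kkl}+h_{p_kp_k}\lambda_k^2+O(1+|\lambda_k|).
\end{equation}
In particular, with $\bar c=\bar g_{n+1,n+1}(0)$,
\begin{equation}\label{4.7}
\partial_k\hat g_{ij}=O(1),\qquad\partial_{kk}\hat g_{ij}=2\bar c\,\lambda_k^2\delta_{ik}\delta_{jk}+O(1+|\lambda_k|).
\end{equation}
Let $F^{ii}$ and $\tau$ be as in Proposition \ref{prop2.1}, and put
\[
L=F^{ii}\partial_{ii}-(F^{ii}A_{ii,p_k}+f_{p_k})\partial_k,\qquad U=W_{11}/\hat g_{11}.
\]
Near the origin $U\le\lambda_1$, with equality at the origin.

\begin{lemma}\label{lem4.1}
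At the origin,
\begin{align}
\label{4.8}|Lu_k|&\le C\lambda_1\tau,\\
\label{4.9}LU&\ge\tfrac32|U'|^2-C\tau|U_1|-C\lambda_1^2\tau .
\end{align}
\end{lemma}

\begin{proof}
Put $G=\hat g^{-1/2}$ and $S=GWG$, so that $\sigma_2(S)=\hat f$. Differentiating once and using \eqref{4.7} and \eqref{2.3}, we get
\[
F^{ii}W_{ii,k}=\partial_k\hat f+O(\lambda_1\tau).
\]
This gives \eqref{4.8}, and also $F^{ii}u_{iik}=O(\lambda_1^2)$.

Let a dot denote $\partial/\partial y_1$. Differentiating twice gives
\begin{equation}\label{4.10}
F^{ii}\ddot S_{ii}=\partial_{11}\hat f-2\sigma_2(\dot S).
\end{equation}
Write $\dot S=\mu W+Z$ with $\mu\in\R$ and $\tr Z=0$. The once differentiated equation reads $2\mu f+F^{ii}Z_{ii}=\partial_1\hat f$. Since $\sigma_2(\dot S)=\mu^2f+\mu F^{ii}Z_{ii}-\frac12|Z|^2$, it follows that
\begin{equation}\label{4.11}
-2\sigma_2(\dot S)=|Z|^2+2f\mu^2-2\mu\,\partial_1\hat f\ge|Z|^2-C\lambda_1^2 .
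\end{equation}
We have $\dot S=\dot W+O(\lambda_1)$, $U_k=W_{11,k}+O(\lambda_1)$ and $W_{1k,1}=W_{11,k}+O(\lambda_1)$. Therefore
\begin{equation}\label{4.12}
Z_{1k}=U_k+O(\lambda_1)\quad(k\ge2),\qquad\lambda_1|\mu|\le|U_1|+|Z|+C\lambda_1 .
\end{equation}
Put $\mathcal E=\lambda_1|Z|+\tau|U_1|+\lambda_1^2\tau$. By \eqref{4.12} and Proposition \ref{prop2.1},
\begin{equation}\label{4.13}
\sum_{i,j}F^{ii}|\dot W_{ij}|+\sum_kF^{kk}|U_k|\le C\mathcal E .
\end{equation}
Next,
\[
\ddot S=\ddot W+2(\dot G\dot W+\dot W\dot G)+2\dot GW\dot G+\ddot GW+W\ddot G,
\]
where $\dot G=O(1)$ and $\ddot G=-\bar c\lambda_1^2\,e_1\otimes e_1+O(\lambda_1)$ by \eqref{4.7}. Hence
\[
F^{ii}\ddot S_{ii}=F^{ii}W_{ii,11}-2\bar cF^{11}\lambda_1^3+O(\mathcal E).
\]
Together with \eqref{4.10}, \eqref{4.11} and \eqref{4.6}, this gives
\begin{equation}\label{4.14}
F^{ii}W_{ii,11}\ge f_{p_k}u_{11k}+|Z|^2+2\bar cF^{11}\lambda_1^3-C\mathcal E .
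\end{equation}

Now $W_{11,ii}=W_{ii,11}+\partial_{11}\hat A_{ii}-\partial_{ii}\hat A_{11}$. By \eqref{4.6}, \eqref{2.3} and the bound $F^{ii}u_{iik}=O(\lambda_1^2)$, we have $F^{ii}\partial_{ii}\hat A_{11}=O(\lambda_1^2\tau)$. By \eqref{4.6}, \eqref{2.1}, \eqref{2.2} and \eqref{4.4},
\[
F^{ii}\partial_{11}\hat A_{ii}=F^{ii}A_{ii,p_k}u_{11k}+\lambda_1^3a''(0)+O(\lambda_1^2\tau)\ge F^{ii}A_{ii,p_k}u_{11k}-C\mathcal E .
\]
Since $u_{11k}=W_{11,k}+O(\lambda_1)$, we conclude from \eqref{4.14} that
\[
LW_{11}\ge|Z|^2+2\bar cF^{11}\lambda_1^3-C\mathcal E .
\]
On the other hand, \eqref{4.7} and \eqref{4.13} give
\[
LW_{11}=LU+\lambda_1L\hat g_{11}+2F^{kk}U_k\,\partial_k\hat g_{11}=LU+2\bar cF^{11}\lambda_1^3+O(\mathcal E).
\]
The terms containing $\bar c$ cancel, so $LU\ge|Z|^2-C\mathcal E$. As $|Z|^2\ge2\sum_{k\ge2}Z_{1k}^2$, \eqref{4.9} follows from \eqref{4.12} and Young's inequality.
\end{proof}

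\begin{lemma}\label{lem4.2}
At the origin, $|D\eta|\le C$ and $L\eta\ge-C\lambda_1$. Moreover, there is a constant $\ve_2>0$ such that
\begin{equation}\label{4.15}
L\eta\ge\tfrac12\delta_0\lambda_1-C\tau\qquad\text{if }|\eta'|\le\ve_2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $F^{ii}u_{ii}=2f+F^{ii}A_{ii}=\lambda_1a(0)+O(\tau)$. Recall that $D\uv$ and $D^2\uv$ are bounded. By \eqref{2.1}, \eqref{2.2}, \eqref{4.4} and \eqref{4.5},
\[
L\eta=\lambda_1\Big\{\sum_{i\ge2}D^2\uv(\zeta_i,\zeta_i)-a(0)-\eta_1a'(0)\Big\}+O(\lambda_1|\eta'|+\tau),
\]
because the two terms containing $\theta^1\eta_1a(0)$ cancel. This proves the first assertions.

In the old coordinates, $D\uv=\bar p+\eta_1\xi^1+O(|\eta'|)$. If $|\eta'|$ is small, then $\bar p+\eta_1\xi^1\in P''$, and convexity gives $a(0)+\eta_1a'(0)\le a(\eta_1)$. The vectors $\zeta_2,\dots,\zeta_n$ are orthonormal for $g(X_1,\bar p+\eta_1\xi^1)$. The values of $g$ and $A$ at this point differ by $O(|\eta'|)$ from their values at $(X_1,D\uv)$. So by \eqref{3.1}, the expression in braces is at least $\delta_0-C|\eta'|$, and \eqref{4.15} follows.
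\end{proof}

We can now complete the proof. Put
\[
b=\log U,\qquad\psi=-\log\omega(Du),\qquad\varphi=\gamma\log\eta .
\]
Then $b+\psi+\varphi$ has a local maximum at the origin. Suppose that $\eta\lambda_1\ge\gamma/\ve$ there, where $\ve\in(0,1)$ is a small constant. The constants $C,c_1,c_2$ below are independent of $\gamma$ and $\ve$. Since $b_k=-\psi_k-\varphi_k$, we have
\begin{equation}\label{4.16}
|D\varphi|\le C\ve\lambda_1,\qquad|D\psi|+|Db|\le C\lambda_1,\qquad|\psi'|\le C\tau .
\end{equation}
By \eqref{4.3}, \eqref{4.8} and the inequality $F^{11}\lambda_1^2\ge c\lambda_1\tau^2$,
\[
L\psi\ge F^{kk}\psi_k^2+c_1\lambda_1\tau^2-C\lambda_1\tau .
\]
Combining this with \eqref{4.9}, we obtain
\begin{equation}\label{4.17}
0\ge L(b+\psi+\varphi)\ge\tfrac32\lambda_1|b'|^2+\sum_k\Xi_k+c_1\lambda_1\tau^2-C\lambda_1\tau+\gamma\frac{L\eta}\eta ,
\end{equation}
where $\Xi_k=F^{kk}(\psi_k^2-b_k^2-\varphi_k^2/\gamma)$. By \eqref{4.16}, $\Xi_k\ge-C\ve F^{kk}\lambda_1^2$ for each $k$. Using \eqref{2.2}, fix $\ve_0>0$ such that $\tau\le\ve_0\lambda_1$ implies $F^{kk}\le\frac54\lambda_1$ for $k\ge2$.

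\emph{Case 1: $\tau\ge\ve_0\lambda_1$.} By Lemma \ref{lem4.2}, $\gamma L\eta/\eta\ge-C\ve\lambda_1^2$. So \eqref{4.17} gives
\[
0\ge(c_1\ve_0^2-C\ve)\lambda_1^3-C\lambda_1^2 .
\]
This is impossible for small $\ve$, since $\lambda_1\ge\delta_0/\ve$.

\emph{Case 2: $\tau\le\ve_0\lambda_1$.} We use $\Xi_1\ge-C\ve\lambda_1\tau^2$, and $\Xi_k\ge-\frac54\lambda_1(b_k^2+\varphi_k^2/\gamma)$ for $k\ge2$. For small $\ve$, \eqref{4.17} gives
\[
0\ge\frac14|b'|^2-\frac5{4\gamma}|\varphi'|^2+\frac{c_1}2\tau^2-C+\frac{\gamma L\eta}{\eta\lambda_1}.
\]
Since $|\varphi'|^2\le2|b'|^2+C\tau^2$, we have $\frac14|b'|^2+\frac{c_1}4\tau^2\ge2c_2|\varphi'|^2$ for some $c_2>0$. So if $\gamma\ge5/(4c_2)$,
\[
0\ge c_2\Big(\frac\gamma\eta\Big)^2|\eta'|^2+\frac{c_1}4\tau^2-C+\frac{\gamma L\eta}{\eta\lambda_1}.
\]
If $|\eta'|\le\ve_2$, the last term is at least $\delta_0\gamma/(2\eta)-C\ve\tau$, by \eqref{4.15}. If $|\eta'|>\ve_2$, it is at least $-C\gamma/\eta$, while the first term is at least $c_2\ve_2^2(\gamma/\eta)^2$. In both cases $\gamma/\eta\le C$. Since $\eta\le1/\delta_0$, this is impossible for large $\gamma$.

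With $\gamma$ and $\ve$ fixed in this way, $\eta\lambda_1\le\gamma/\ve$ at $x_1$. This proves that (H1) and (H2) are sufficient. \qed

\section{Proof of Theorem \ref{th1.1}: necessity}

Suppose that (H1) or (H2) fails at some $J_0$ and $\xi$. We make an affine change of $x$ and subtract a quadratic polynomial from $u$. These operations affect neither the two conditions nor the interior estimate. So we may assume that $J_0=0$, $\xi=e_1$, $g(0)=I$ and $A(0)=0$. In this section Greek indices run from $2$ to $n$, $y=(y_1,y')$, $\Delta'=\sum_\alpha\partial_{\alpha\alpha}$ and $f_0=f(0)$.

\subsection*{The partial Legendre transform}
Let $w(y)$ be smooth on a ball, with $w_{11}>0$. Then $y\mapsto x=(w_1,y')$ is a diffeomorphism onto its image. The function $u(x)=y_1w_1-w$ satisfies
\[
Du=(y_1,-D_{y'}w),\qquad D^2u=-D^2_{y'}w+\frac{\theta\otimes\theta}{w_{11}},\qquad\theta=(1,-D_{y'}w_1),
\]
where $D^2_{y'}w$ is extended by zero in the first row and column. Let $J=\big((w_1,y'),\,y_1w_1-w,\,(y_1,-D_{y'}w)\big)$ and $M=-D^2_{y'}w-A(J)$. By \eqref{2.4}, equation \eqref{1.1} is equivalent to
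\begin{equation}\label{5.1}
\mathcal G[w]:=|\theta|_g^2\,\tr^J_{\theta^\perp}M+w_{11}\big(\sigma_2(g^{-1}M)-f\big)=0 .
\end{equation}
The operator $\mathcal G$ is smooth near the zero $2$-jet at $y=0$, whatever the sign of $w_{11}$. It vanishes at that jet, and the principal part of its linearization there is $-L_0$, where $L_0=\Delta'+f_0\partial_{11}$ is elliptic. If the $2$-jet of $w$ is small and $w_{11}>0$, then $\tr_gW=\tr_gM+|\theta|_g^2/w_{11}>0$, so $u$ is admissible. We shall find solutions of \eqref{5.1} for which $w_{11}$ has an arbitrarily small positive interior minimum.

\begin{lemma}\label{lem5.1}
There are $\mu>0$ and a polynomial $w^*=O(|y|^3)$ such that
\[
w^*_{11}=\mu|y|^2,\qquad\mathcal G[w^*]=O(|y|^3).
\]
\end{lemma}

\begin{proof}
Let $T$ be a trace-free symmetric $(n-1)\times(n-1)$ matrix, and put $q_{\alpha\beta}=T_{\alpha\beta}-A_{\alpha\beta,p_1}(0)$. Consider
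\[
Q_3=\tfrac12y_1q_{\alpha\beta}y_\alpha y_\beta+k(y'),
\]
where $k$ is a homogeneous cubic. On the $y_1$-axis we have $J=(0,0,y_1e_1)$ and $\theta=e_1$, so
\begin{equation}\label{5.2}
\mathcal G[Q_3](y_1,0)=-g^{11}\gamma^{\alpha\beta}\,(y_1q_{\alpha\beta}+A_{\alpha\beta}),
\end{equation}
where $(\gamma^{\alpha\beta})$ is the inverse of the block $(g_{\alpha\beta})$. The linear part of $\mathcal G[Q_3]$ is $-\Delta'Q_3$ plus a linear form independent of $Q_3$. By \eqref{5.2} and $\tr T=0$, it does not involve $y_1$. So we can choose $k$ to make it vanish. Then $\mathcal G[Q_3]=\mathcal R+O(|y|^3)$ for a quadratic form $\mathcal R$, and \eqref{5.2} gives
\[
\partial_{11}\mathcal R=2\sum_{\alpha,\beta}g_{\alpha\beta,p_1}(0)\,T_{\alpha\beta}-\sum_\alpha A_{\alpha\alpha,p_1p_1}(0).
\]
If (H2) fails, take $T=0$. If (H1) fails, take for $T$ a large multiple of the trace-free part of $(g_{\alpha\beta,p_1}(0))$. In either case $\partial_{11}\mathcal R>0$. Define $\mu>0$ by
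\[
2(n-1+f_0)\,\mu=\partial_{11}\mathcal R .
\]
Take a homogeneous quartic $Q_4$ with $\partial_{11}Q_4=\mu|y|^2$. By the choice of $\mu$, the quadratic form $\mathcal R-L_0Q_4$ is affine in $y_1$. It therefore equals $\Delta'$ of a homogeneous quartic that is affine in $y_1$. Adding this quartic to $Q_4$, we get $L_0Q_4=\mathcal R$ without changing $\partial_{11}Q_4$. Then $w^*=Q_3+Q_4$ has the required properties.
\end{proof}

Let $h=y_1^2-\frac{f_0}{n-1}|y'|^2$, so that $L_0h=0$, and put $s_0=\mu/100$. We look for solutions of \eqref{5.1} in $B_\rho$ of the form
\[
w(y)=w^*(y)+\rho^4\phi(y/\rho),\qquad\phi=sh\ \text{ on }\partial B_1,\qquad|s|\le s_0 .
\]
By Lemma \ref{lem5.1}, the map $\phi\mapsto\rho^{-2}\mathcal G[w](\rho\,\cdot)$ from $C^{2,1/2}(\overline B_1)$ to $C^{1/2}(\overline B_1)$ differs from $-L_0$ by $O(\rho)$ in the $C^1$ sense on bounded sets. For small $\rho$, Schauder theory and the contraction principle give a solution $\phi=sh+O(\rho)$ in $C^{2,1/2}(\overline B_1)$, depending continuously on $s$. It is smooth in the interior, and
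\[
\rho^{-2}w_{11}(\rho y)=\mu|y|^2+2s+O(\rho)\qquad\text{for }|y|\le1 .
\]

Fix $\rho$ small. The minimum of $w_{11}$ over $\overline B_\rho$ is positive for $s=s_0$ and negative for $s=-s_0$. For all $|s|\le s_0$ we have
\begin{equation}\label{5.3}
w_{11}\ge\mu\rho^2/30\qquad\text{in }B_\rho\setminus B_{\rho/4}.
\end{equation}
So for each large $j$ there is a solution $w^j$ with $\min w^j_{11}=1/j$, and this minimum is attained at a point $y^j\in B_{\rho/4}$. Let $u^j$ be the corresponding smooth admissible solution of \eqref{1.1}, and let $x^j$ be the image of $y^j$.

The jets of $u^j$ lie in a fixed compact subset of $\mathcal U$. For $|y'|\le\rho/2$, \eqref{5.3} shows that $w^j_1(\pm\rho/2,y')$ differs from $w^j_1(y^j_1,y')$ by at least $\mu\rho^3/120$. Since the $w_1^j$ are uniformly Lipschitz, the domain of $u^j$ contains a ball $B_R(x^j)$ with $R>0$ independent of $j$. But $u^j_{11}(x^j)=j$. Thus \eqref{1.1} does not have the interior $C^2$ estimate, and Theorem \ref{th1.1} is proved. \qed

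\begin{remark}
The inequality $F^{11}\lambda_1^2\ge c\sum F^{ii}$ is essential in Sections 3 and 4, and it fails for $\sigma_k$ with $k\ge3$. This is consistent with the examples in \cite{P78, U90}. We do not know the optimal dependence of the constant in \eqref{1.2} on the gradient bound in the generality of Theorem \ref{th1.1}.
\end{remark}

\end{document}
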